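\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\newcommand{\db}{\bar\partial}
\newcommand{\cV}{\mathcal V}
\newcommand{\cA}{\mathcal A}
\newcommand{\res}{\operatorname{res}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\supp}{\operatorname{supp}}

\begin{document}
\title[The holomorphic instanton complex]{Analytic and topological realizations of the holomorphic instanton complex}
\author{Claude}
\date{Autonomous unpublished manuscript}

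\begin{abstract}
Deforming the Dolbeault operator by a moment map, Witten obtained the equivariant holomorphic Morse inequalities. In de Rham theory, the small eigenspaces of such a deformation give more than inequalities: they form a complex isomorphic to the Thom-Smale complex. We prove the holomorphic counterpart of this theorem. First, for a holomorphic torus action with a Morse-Bott Hamiltonian, we use residue currents to build a finite dimensional complex for each weight. It computes the Dolbeault cohomology of the open unions of Bia\l ynicki-Birula cells, and on a flag manifold it gives the dual Bernstein-Gelfand-Gelfand resolution. Second, we prove that the Witten instanton complex is isomorphic to it, by a map which is asymptotically an isometry. We assume no transversality, and the fixed points need not be isolated. It follows that every nonzero small eigenvalue is asymptotic to $cT^{-r}e^{-2T\ell}$, where $c,r,\ell$ are read from a spectral sequence. Third, we prove the isomorphism and find the exponential rates for an arbitrary compact Lie group. This covers the Tian-Zhang deformation by the norm square of the moment map, also when the reduction is singular.
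\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
Witten \cite{W1} proposed to study a Morse function $f$ through the operator $e^{-Tf}de^{Tf}$. As $T\to+\infty$, the eigenforms with small eigenvalues concentrate at the critical points, and he predicted that tunneling between these points reproduces the Thom-Smale differential. Helffer and Sj\"ostrand \cite{HS} proved the prediction. Bismut and Zhang \cite{BZ} showed that integration over the unstable manifolds is a cochain isomorphism. For Morse-Bott functions whose critical set is a finite union of orbits of a compact connected group, Zhuang \cite{Z} obtained such an isomorphism by passing to invariant forms, which makes the model spaces finite dimensional.

Witten also introduced a second deformation \cite{W2}, in which invariant Morse-Bott functions arise by themselves. Here $d$ is replaced by the Dolbeault operator, and $f$ is the moment map of a circle action on a K\"ahler manifold. The resulting holomorphic Morse inequalities were proved by Mathai-Wu \cite{MW} and Wu-Zhang \cite{WZ}, and were extended to singular spaces by Jayasinghe \cite{J}. Tian and Zhang \cite{TZ} used the same deformation, with the norm square of the moment map, in their proof of the Guillemin-Sternberg conjecture. On the topological side, Wu \cite{Wu} proposed a local cohomology spectral sequence as the holomorphic instanton complex, and Teleman \cite{Te} developed the corresponding theory for nonabelian groups. Frenkel, Losev and Nekrasov \cite{FLN} found the Grothendieck-Cousin complex in the formal limit $T=\infty$.

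This leaves the question answered in de Rham theory by \cite{HS,BZ}: does tunneling produce these differentials? To our knowledge, the analytic results so far count the small eigenvalues, but determine neither the differential on their eigenspaces nor their size. There are three obstacles. First, all Morse indices are even and no flow line is isolated, so there is nothing to count. Second, the flow is dictated by the group action, so transversality can fail and cannot be restored by a perturbation. Third, a fixed component usually has no holomorphic tubular neighborhood.

In this paper, we answer the question affirmatively in the following setting.

\begin{assumption}
Let $(M,J)$ be a compact complex manifold of dimension $n$, and $E$ be a holomorphic vector bundle on $M$. A compact Lie group $G$ acts holomorphically on both and preserves Hermitian metrics on $TM$ and $E$. Let $f$ be a nonconstant smooth invariant function, $Y=\nabla f$, and $\varphi_t$ be the flow of $Y$. We always assume (a1). We assume (a2) except in Theorem \ref{general} and Sections \ref{s2} and \ref{s7}.
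\begin{enumerate}[label=(a\arabic*)]
\item There is a smooth equivariant map $\xi:M\to\mathfrak g$ with $Y(x)=J\xi(x)_M(x)$, and $f$ has finitely many critical values.
\item The map $\xi$ is a constant $v$, and $\exp(\mathbb Rv)$ is dense in $G$.
\end{enumerate}
\end{assumption}

\begin{remark}
Suppose that $M$ is K\"ahler with moment map $\mu$. For a torus and a generic $v$, the function $\langle\mu,v\rangle$ satisfies (a1) and (a2). For any $G$, the function $|\mu|^2/2$ satisfies (a1) \cite{Ki}. We will not need the K\"ahler condition. As in \cite{Z}, we work with invariant forms. Every other isotypic component is reached by tensoring $E$ with a representation of $G$.
\end{remark}

We start with the topological side. For an invariant open set $X$, let $\Omega^q(X)^G$ be the space of invariant smooth $E$-valued $(0,q)$-forms on $X$. Its $\db$-cohomology is $H^q(X,E)^G$.

By (a2), $f$ is Morse-Bott and its critical set is the fixed point set. Each component $B$ is a complex submanifold. The Hessian splits its normal bundle into holomorphic subbundles $N=N^+\oplus N^-$ of ranks $\nu^+$ and $\nu=\nu_B$. In unitary coordinates $y=(z,w)$ on a fiber, the quadratic part of $f$ is
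\begin{equation}
f_2=\frac12\sum_j a_j^+|z_j|^2-\frac12\sum_j a_j^-|w_j|^2,
\end{equation}
with constants $a_j^\pm>0$. With $S$ denoting the symmetric algebra, we define
\begin{equation}
\cV_B=\left(S(N^{+*})\otimes S(N^-)\otimes\det N^-\otimes E|_B\right)^G .
\end{equation}
We write its monomials as $z^\beta w^{-\gamma-1}\otimes e$, where $w^{-\gamma-1}$ is dual to $w^\gamma dw_1\wedge\cdots\wedge dw_\nu$. The $v$-weights of all $z_j$ and $w_j^{-1}$ have the same sign, so $\cV_B$ has finite rank. Let $\cV_{B,\kappa}$ be the summand where $|\beta|-|\gamma|+\nu^+-\nu=\kappa$. We declare monomials with different $(\beta,\gamma)$ to be orthogonal, and put
\begin{equation}\label{metric}
|z^\beta w^{-\gamma-1}\otimes e|^2=\prod_j\frac{\pi\,\beta_j!}{(a_j^+)^{\beta_j+1}}\ \prod_j\frac{2\pi\,(a_j^-)^{\gamma_j+1}}{\gamma_j!}\ |e|^2 .
\end{equation}
The space of $q$-cochains is
\begin{equation}
C^q=\bigoplus_{B,\kappa}H^{q-\nu_B}(B,\cV_{B,\kappa}),
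\end{equation}
with the $L^2$-metric of harmonic forms.

We write $B'\prec B$ if a chain of nonconstant flow lines descends from $B$ to $B'$. A set $\Sigma$ of components is a \emph{lower set} if $B'\prec B\in\Sigma$ implies $B'\in\Sigma$. Let $W_B$ be the Bia\l ynicki-Birula cell of points $x$ for which $\varphi_{-t}(x)$ tends to $B$ as $t\to+\infty$. We put $M_\Sigma=\bigcup_{B\in\Sigma}W_B$, and let $C^*_\Sigma$ be the sum of the summands of $C^*$ with $B\in\Sigma$.

\begin{theorem}\label{top}
There are a differential $\partial$ on $C^*$ and a cochain map $\Phi:\Omega^*(M)^G\to C^*$ with the following properties.
\begin{enumerate}[label=(\roman*)]
\item The component of $\partial$ from $(B',\kappa')$ to $(B,\kappa)$ vanishes unless $B'\prec B$, or $B'=B$ and $\kappa'<\kappa$.
\item For every lower set $\Sigma$, the set $M_\Sigma$ is open, and $\Phi$ induces a quasi-isomorphism from $\Omega^*(M_\Sigma)^G$ to the quotient complex $C^*_\Sigma$.
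\item The $B$-component of $\Phi$ is given by currents supported in $B\cup\{f<f(B)\}$. Near $B$, they are residue currents along the unstable manifold of $B$; see \eqref{Psi}.
\end{enumerate}
\end{theorem}

\begin{definition}
We call $(C^*,\partial)$ the $G$-invariant holomorphic Thom-Smale complex.
\end{definition}

By (ii), this complex gives the invariant part of the local cohomology spectral sequence considered in \cite{Wu}. For a flag manifold, it is a weight space of the dual Bernstein-Gelfand-Gelfand (BGG) resolution (Corollary \ref{cousin}).

We turn to the analytic side. Put $\db_T=e^{-Tf}\db e^{Tf}$ and $D_T=\db_T+\db_T^*$.

\begin{definition}
Let $F_T^q(\alpha)$ be the sum of the eigenspaces of $D_T^2$ in $\Omega^q(M)^G$ with eigenvalues at most $\alpha$. We call $(F_T^*(\alpha),\db_T)$ the $G$-invariant holomorphic Witten instanton complex.
\end{definition}

Let $\alpha_0\in(0,+\infty]$ be the least positive eigenvalue of the Kodaira Laplacians of the bundles $\cV_B$. For $x=\sum x_{B,\kappa}\in C^*$, put
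\begin{equation}\label{normT}
\|x\|_T^2=\sum_{B,\kappa}e^{-2Tf(B)}\,T^{-\kappa}\,|x_{B,\kappa}|^2 .
\end{equation}
Our second main result is the analytic realization.

\begin{theorem}\label{main}
Let $0<\alpha<\alpha_0$. For all sufficiently large $T$, the map
\begin{equation}
\Phi_T:F^*_T(\alpha)\to C^*,\qquad u\mapsto\Phi(e^{Tf}u),
\end{equation}
is a cochain isomorphism. Moreover, $\|\Phi_Tu\|_T=(1+O(T^{-1/4}))\|u\|$ uniformly in $u$.
\end{theorem}

We order the pairs $(f(B),\kappa)\in\mathbb R\times\mathbb Z$ lexicographically. They filter $C^*$, and the associated spectral sequence has differentials $d_{\ell,r}$ of degrees $(\ell,r)>(0,0)$. Its pages are subquotients of $C^*$, so they carry metrics independent of $T$.

\begin{corollary}\label{tunnel}
The nonzero eigenvalues of $\db_T^*\db_T$ on $F_T^q(\alpha)$ are, with multiplicity,
\begin{equation}
\sigma^2\,T^{-r}e^{-2T\ell}\left(1+O(T^{-1/4})\right),
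\end{equation}
where $\sigma$ runs over the nonzero singular values of the maps $d_{\ell,r}$ on $q$-cochains.
\end{corollary}

\begin{remark}
The differential $\partial$ depends on choices, but the corollary shows that the numbers $\sigma,\ell,r$ do not. In de Rham theory, the eigenvalues tending to zero are exponentially small, even for Morse-Bott functions (see \cite[Section 1.1]{LNV}). Here the case $\ell=0$ occurs: Example \ref{poly} has an eigenvalue asymptotic to $2/T$.
\end{remark}

Finally, we drop (a2). The group may now be nonabelian, and the critical set may be singular. Let $c_1<\cdots<c_s$ be the critical values, and $\ell_0=\min(c_{i+1}-c_i)$. Put $M_0=\emptyset$ and
\begin{equation}
M_i=\Big\{x:\lim_{t\to+\infty}f(\varphi_{-t}x)\leqslant c_i\Big\},\qquad
\widehat C^q=\bigoplus_{i=1}^s H^q(M_i,M_{i-1};E)^G .
\end{equation}
The sets $M_i$ are open. For $f=|\mu|^2/2$, the summands of $\widehat C^*$ are the local cohomology groups along the Kirwan-Ness strata studied in \cite{Te}. The sequence of restriction maps $H^q(M_s,E)^G\to\cdots\to H^q(M_1,E)^G$ splits into one dimensional interval summands. A summand that is nonzero exactly on the $M_j$ with $i\leqslant j<k$, for some $k\leqslant s$, is called a \emph{finite bar} of degree $q$ and length $c_k-c_i$.

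\begin{theorem}\label{general}
Assume only {\rm(a1)}. Then $\widehat C^*$ is finite dimensional. It has a differential strictly raising $i$, and there is a cochain map $\widehat\Phi:\Omega^*(M)^G\to\widehat C^*$ that induces a quasi-isomorphism from each $\Omega^*(M_i)^G$ to the quotient complex formed by the first $i$ summands. For $0<\varepsilon<2\ell_0$ and all sufficiently large $T$, the map
\begin{equation}
F_T^*(e^{-\varepsilon T})\to\widehat C^*,\qquad u\mapsto\widehat\Phi(e^{Tf}u),
\end{equation}
is a cochain isomorphism. The nonzero eigenvalues of $\db_T^*\db_T$ on $F_T^q(e^{-\varepsilon T})$ correspond bijectively to the finite bars of degree $q$. A bar of length $\ell$ gives an eigenvalue $e^{-2T\ell+o(T)}$.
\end{theorem}

We do not determine the prefactors in this generality. The description of exponential rates by bars is due, in de Rham theory, to Le Peutrec, Nier and Viterbo \cite{LNV}.

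The main idea is that on invariant forms, the derivative along $Y$ is $\db$-homotopic to zero. Thus the gradient flow acts on the invariant Dolbeault complex as it acts on the de Rham complex in Harvey-Lawson \cite{HL}; compare \cite{FLN}. We pass to the infinite time limit only near one fixed component at a time, so transversality is never needed. The local results are assembled in the manner of Franzosa's connection matrices \cite{Fr}. On the analytic side, we follow the localization of Bismut-Lebeau \cite{BL} and Wu-Zhang \cite{WZ}. As in \cite{BZ}, the map $\Phi_T$ is exactly a cochain map, so its leading term controls even the exponentially small eigenvalues.

Section \ref{s2} constructs the homotopy. Sections \ref{s3} and \ref{s4} prove Theorem \ref{top}. Sections \ref{s5} and \ref{s6} prove Theorem \ref{main} and Corollary \ref{tunnel}. Section \ref{s7} proves Theorem \ref{general}, and Section \ref{s8} gives examples and corollaries.

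\section{G-invariant construction}\label{s2}
In this section, we make the gradient flow act on invariant forms and currents, and we record an algebraic lemma. Brackets denote supercommutators, and $\iota$ is the contraction with $Y^{0,1}$.

\begin{lemma}\label{transport}
There is an equivariant operator $L=\nabla_Y+(\text{order zero})$ on $E$-valued $(0,*)$-forms that equals $2[\db,\iota]$ on invariant forms. The operator $U_t=e^{-tL}$ satisfies $\supp U_tu=\varphi_t(\supp u)$. On $\Omega^*(M)^G$, it commutes with $\db$ and $\iota$, and
\begin{equation}\label{homotopy}
1-U_t=[\db,h_t],\qquad h_t=2\int_0^t\iota\, U_{t'}\,dt' .
\end{equation}
\end{lemma}
\begin{proof}
The operator $2[\db,\iota]$ has the principal symbol of the derivative along $2Y^{0,1}=Y-\sqrt{-1}\,\xi_M$. Write $\xi=\sum\xi^ke_k$ in a basis of $\mathfrak g$, and let $\mathcal L_{e_k}$ be the Lie derivatives. We take
\[
L=2[\db,\iota]+\sqrt{-1}\sum\xi^k\mathcal L_{e_k}.
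\]
Then $U_t$ is obtained by solving a linear differential equation along the flow lines. It preserves invariant forms. On these, $L$ commutes with $\db$ and $\iota$, and hence so does $U_t$. Integrating $\frac{d}{dt}U_t=-LU_t$ gives \eqref{homotopy}.
\end{proof}

Let $\cA(X)$ be the topological dual of $\Omega^*(X)^G$. We denote transposes by ${}^\vee$ and put $b=\db^\vee$. Up to signs, $(\cA(X),b)$ is the Dolbeault complex of invariant $E^*$-valued $(n,*)$-currents with compact support in $X$. We use the following form of Serre duality \cite{Se,La}.

\begin{lemma}\label{duality}
If one of $\Omega^*(X)^G$ and $\cA(X)$ has finite dimensional cohomology, then their cohomologies are dual to each other.
\end{lemma}
\begin{proof}
These are a Fr\'echet-Schwartz space and its dual. By the open mapping theorem, a differential with finite dimensional cohomology has closed range. Then so does its transpose, and the Hahn-Banach theorem gives the duality.
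\end{proof}

We call an invariant open set $X$ \emph{descending} if $\varphi_{-t}(X)\subseteq X$ for $t\geqslant0$.

\begin{lemma}\label{deform}
Let $X'\subseteq X$ be descending sets such that every point of $X$ is carried into $X'$ by some $\varphi_{-t}$. Then $\cA(X')\to\cA(X)$ is a quasi-isomorphism.
\end{lemma}
\begin{proof}
Both complexes are preserved by $U_t^\vee$ and $h_t^\vee$ for $t\geqslant0$. A given element of $\cA(X)$ is sent into $\cA(X')$ by $U_t^\vee$ when $t$ is large. By \eqref{homotopy}, the quotient complex is acyclic.
\end{proof}

The next lemma is a form of homological perturbation. Let a complex $\mathsf C$, possibly of infinite dimension, have a second grading by a finite subset of an ordered abelian group. The word \emph{level} will refer to this grading. We call an operator \emph{unipotent} if it is the identity plus terms of positive level. Such an operator is invertible.

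\begin{lemma}\label{reduce}
Write the differential as $\partial=\sum_{s\geqslant s_0}\partial_s$, with $\partial_s$ of level $s$. Choose bigraded decompositions $\mathsf C=\ker\partial_{s_0}\oplus\mathsf S$ and $\ker\partial_{s_0}=\mathsf H\oplus\im\partial_{s_0}$. There is a unipotent $\Theta$ such that $\Theta^{-1}\partial\Theta$ is the direct sum of $\partial_{s_0}$ on $\mathsf S\oplus\im\partial_{s_0}$ and a differential on $\mathsf H$ whose terms have levels greater than $s_0$.
\end{lemma}
\begin{proof}
Let $h$ be the inverse of $\partial_{s_0}:\mathsf S\to\im\partial_{s_0}$, extended by zero on $\mathsf H\oplus\mathsf S$. Then $h\partial|_{\mathsf S}$ is unipotent. We define
\[
\Theta=1\text{ on }\mathsf S,\qquad\Theta=\partial h\text{ on }\im\partial_{s_0},\qquad\Theta=1-(h\partial|_{\mathsf S})^{-1}h\partial\text{ on }\mathsf H .
\]
This map is unipotent, and it intertwines $\partial_{s_0}$ with $\partial$ on $\mathsf S\oplus\im\partial_{s_0}$. Also, $\Theta\mathsf H=\ker h\cap\ker h\partial$ is a subcomplex. The term of level $s_0$ in $\Theta^{-1}\partial\Theta$ is $\partial_{s_0}$, which vanishes on $\mathsf H$.
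\end{proof}

Suppose that $\mathsf C$ is finite dimensional and has a metric for which the gradings are orthogonal. We can take orthogonal complements in Lemma \ref{reduce}, and then repeat the lemma on $\mathsf H$. After finitely many steps, we get a unipotent $\Theta$ and an orthogonal decomposition
\begin{equation}\label{normal}
(\mathsf C,\Theta^{-1}\partial\Theta)=(\mathsf H_\infty,0)\oplus\bigoplus_s(\mathsf A_s,d_s),
\end{equation}
where $d_s$ is acyclic and has level $s$. As $\Theta$ is the identity on the associated graded space, the $d_s$, extended by zero, are the differentials of the spectral sequence with its subquotient metrics.

\section{Tubular neighborhoods and residues}\label{s3}
In this section, we compute the contribution of one fixed component $B$. Let $\pi:N\to B$ be the projection, and $\db^N$ be the Dolbeault operator of $\pi^*(E|_B)$ on the total space of $N$. We use holomorphic coordinates $x$ on $B$, and fiber coordinates $y=(z,w)$ given by a holomorphic frame of weight vectors. Neighborhoods that are holomorphic only along the fibers also appear in Kapranov's work \cite{Ka}.

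\begin{lemma}\label{tube}
A neighborhood of $B$ can be identified equivariantly with a neighborhood of the zero section of $N$, and $E$ with $\pi^*(E|_B)$. These identifications are holomorphic on each fiber, and they induce the identity on $TM|_B$ and $E|_B$. They identify $(0,q)$-forms on $M$ and on $N$ in such a way that
\begin{equation}\label{theta}
\db=\db^N+\theta,\qquad\theta=\sum_kd\bar x_k\wedge\Big(\sum_lA_{kl}\partial_{x_l}+\sum_jA'_{kj}\partial_{y_j}+A''_k\Big).
\end{equation}
The coefficients are smooth in $x$ and holomorphic in $y$, with $A,A'=O(|y|^2)$ and $A''=O(|y|)$.
\end{lemma}
\begin{proof}
Locally on $B$, averaging a holomorphic chart and a holomorphic frame over $G$ gives such identifications, and these are holomorphic. In one of these charts, a convex combination of two identifications, with coefficients depending only on $x\in B$, is again equivariant, fiberwise holomorphic, and tangent to the identity. We can therefore patch over a finite cover of $B$, one chart at a time. The same argument applies to $E$.

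Local holomorphic coordinates of $M$ now have the form $(x',y')=(x,y)+O(|y|^2)$, and they are holomorphic in $y$. Hence $T^{0,1}M$ has a frame consisting of the $\partial_{\bar y_j}$ and of
\[
\partial_{\bar x_k}+\sum_l A_{kl}\partial_{x_l}+\sum_j A'_{kj}\partial_{y_j},
\]
where $A,A'$ are determined by requiring that this field annihilate $x'$ and $y'$. They are holomorphic in $y$ and of order $|y|^2$. We identify forms by restricting $d\bar x_k,d\bar y_j$ to $T^{0,1}M$. This gives the dual frame, and it is $\db$-closed. Finally, a holomorphic frame of $E$ differs from the pullback of its restriction to $B$ by a matrix $1+O(|y|)$ holomorphic in $y$. This produces $A''$.
\end{proof}

In these coordinates, $Y=Jv_M$ is linear: $\varphi_t(x,z,w)=(x,e^{ta^+}z,e^{-ta^-}w)$. The operator $\theta$ anticommutes with $\iota$. Thus, on invariant forms,
\begin{equation}\label{euler}
L=2[\db^N,\iota]=2\sum_ja_j^+\big(\bar z_j\partial_{\bar z_j}+d\bar z_j\wedge\iota_{\partial_{\bar z_j}}\big)-2\sum_ja_j^-\big(\bar w_j\partial_{\bar w_j}+d\bar w_j\wedge\iota_{\partial_{\bar w_j}}\big),
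\end{equation}
and $U_t$ is the linear action. We fix a box $V=\{|z|<\epsilon^+,|w|<\epsilon^-\}$, with $\epsilon^+$ so small that $f<f(B)$ on the face $|w|=\epsilon^-$. Then $W_B\cap V=\{w=0\}$. We take the boxes of different components to be disjoint.

Write a form on $N$ as $u=\sum u_{IJ}\wedge d\bar z^I\wedge d\bar w^J$, where the $u_{IJ}$ are forms in $d\bar x$. Let $u_0$ be the coefficient with $I=\emptyset$ and $J=\{1,\dots,\nu\}$, and $d\lambda$ be the Lebesgue measure. For an invariant $u$ with compact support or rapid decay, we define
\begin{equation}\label{res}
\res u=\sum_{\beta,\gamma}\left(\frac1{\pi^\nu\beta!}\int_{\mathbb C^\nu}\partial_z^\beta u_0(x,0,w)\,w^\gamma\,d\lambda(w)\right)z^\beta w^{-\gamma-1}\in\Omega^{0,*}(B,\cV_B).
\end{equation}
Only invariant monomials occur, so the sum is finite. It is independent of the frame, since it is the fiber integral over $N^-$ of holomorphic derivatives of $u$, multiplied by $w^\gamma dw_1\wedge\cdots\wedge dw_\nu$.

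\begin{lemma}\label{reschain}
Let $\db^B$ be the Dolbeault operator of $\cV_B$. On invariant forms with compact support in $V$, we have $\res\circ\,\db=(\db^B+\vartheta)\circ\res$, where $\vartheta$ is a differential operator on $B$ that strictly raises $\kappa$.
\end{lemma}
\begin{proof}
Stokes' formula gives $\res\circ\,\db^N=\db^B\circ\res$. In $\res\theta u$, the coefficients of $\theta$ enter through their $z$-derivatives at $z=0$. These are holomorphic in $w$ and have a fixed weight, so they are polynomials in $w$. We thus only meet terms $y^m\partial_y^{m'}$ with $|m|>|m'|$, possibly composed with some $\partial_{x_l}$. After integration by parts in $w$, such a term expresses the $(\beta,\gamma)$-component through components of $\res u$ for which $|\beta|-|\gamma|$ is smaller by $|m|-|m'|$.
\end{proof}

For a smooth $\cV_B^*$-valued $(\dim B,*)$-form $\eta$ on $B$, we define the \emph{residue current} $[\eta]$ on $V$ by
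\begin{equation}
\langle[\eta],u\rangle=\int_B\eta\wedge\res u .
\end{equation}
It is supported on the local unstable manifold $\{z=0\}$. By Lemma \ref{reschain}, these currents form a complex $\mathcal R_B$. Let $\mathcal G_B$ be the complex of germs of invariant currents along $W_B$ with compact support in $W_B$. The germ of $[\eta]$ is supported on $B$.

\begin{proposition}\label{local}
The map $\mathcal R_B\to\mathcal G_B$ is a quasi-isomorphism.
\end{proposition}
\begin{proof}
\textbf{Step I}. The descending flow preserves $W_B\cap V$ and carries every compact subset of $W_B$ into it. As in Lemma \ref{deform}, we may restrict to germs supported in $W_B\cap V$.

\textbf{Step II}. Call a current \emph{partially smooth} if its coefficients are smooth functions of $(x,w)$ with values in distributions in $z$. Residue currents are partially smooth. We filter by the degree in $d\bar x$. By \eqref{theta}, the graded differential is the fiberwise Dolbeault operator. The usual proof of the Dolbeault-Grothendieck lemma uses only cutoffs and convolution with the Cauchy kernel in one variable. It therefore applies to this operator both on smooth forms and on partially smooth currents. In both cases, the cohomology sheaf consists of the forms of fiber degree zero that are smooth in $x$ and holomorphic in $y$.

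Hence smooth forms are quasi-isomorphic, as a complex of sheaves, to partially smooth currents. By the ordinary Dolbeault lemma, they are also quasi-isomorphic to all currents. These sheaves are soft. The same therefore holds for compactly supported sections along $W_B\cap V$ and, by averaging, for the invariant ones. So we may restrict to partially smooth germs.

\textbf{Step III}. Such a germ is represented by an invariant current $\mathsf s$ on some $V\cap\{|w|<\epsilon\}$, with compact support in the $z$-direction. The operators $U_t^\vee$, $t\geqslant0$, act on these currents. Up to exponential factors in $t$, the number $\langle U_t^\vee\mathsf s,u\rangle$ is the sum of the pairings of the coefficients $\mathsf s^{IJ}(x,z,e^{-ta^-}w)$ with $u_{IJ}(x,e^{-ta^+}z,w)$. We apply Taylor's formula to the former in $w,\bar w$ and to the latter in $z,\bar z$. If the order is high enough, the remainder decays at any prescribed exponential rate, together with any prescribed number of derivatives in $(x,w)$. The terms of the expansion are invariant currents
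\[
u\mapsto\int_B\eta\wedge\int\partial_z^\beta\partial_{\bar z}^{\beta'}u_{IJ}(x,0,w)\,w^\gamma\bar w^{\gamma'}d\lambda(w).
\]
By \eqref{euler} and integration by parts, such a term carries the factor $e^{-2mt}$, where
\[
m=\sum_ja_j^+\beta'_j+\sum_{j\in I}a_j^++\sum_ja_j^-\gamma'_j+\sum_{j\notin J}a_j^-\geqslant0 .
\]
The terms with $m=0$ are exactly the residue currents. Therefore, $U_t^\vee$ converges exponentially to a projection $U_\infty^\vee$ onto $\mathcal R_B$.

By \eqref{res}, we have $\res\circ\,\iota=0$, so $\iota^\vee U_\infty^\vee=0$. Hence $h_t^\vee\mathsf s$ converges to a partially smooth current $h_\infty^\vee\mathsf s$, again with compact support in $z$. Formula \eqref{homotopy} gives $1-U_\infty^\vee=[b,h_\infty^\vee]$, which proves the proposition.
\end{proof}

\section{Topological realization}\label{s4}
In this section, we prove Theorem \ref{top} by attaching the fixed components one at a time.

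We apply Lemma \ref{reduce} to $\mathcal R_B$, with level $-\kappa$, with $s_0=0$, and with the Hodge decomposition on $B$. We obtain a quasi-isomorphic finite dimensional subcomplex $\mathcal H_B\subseteq\mathcal R_B$. It is spanned by currents
\begin{equation}\label{etahat}
\hat\eta=[\eta+\eta'],
\end{equation}
where $\eta$ is harmonic with values in some $\cV_{B,\kappa}^*$, and $\eta'$ takes values in the summands with smaller $\kappa$. By Serre duality on $B$, the map $\eta\mapsto\hat\eta$ identifies $\mathcal H_B$ with the dual of the $B$-summand of $C^*$. In this identification, $b$ strictly lowers $\kappa$.

Suppose that points of $W_{B'}$ converge to a point of $W_B$. A subsequence of their descending trajectories converges to a broken trajectory, so $B'\preceq B$. It follows that $M_\Sigma$ is open for every lower set $\Sigma$. If $B$ is maximal in $\Sigma$, we have the exact sequence
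\begin{equation}\label{ses}
0\to\cA(M_{\Sigma\setminus\{B\}})\to\cA(M_\Sigma)\to\mathcal G_B\to0 .
\end{equation}
Let $\Sigma_B=\{B':B'\prec B\}$ and $X_B=M_{\Sigma_B}\cap\{f<f(B)\}$. The set $X_B$ is descending, and it contains $\{z=0,w\neq0\}\cap V$. We fix an invariant cutoff $\chi$, supported in $V$ and equal to $1$ near $B$.

\begin{proof}[Proof of Theorem \ref{top}]
We construct a differential on $\bigoplus_B\mathcal H_B$ and a chain map $\Psi$ from this space to $\cA(M)$, of the form
\begin{equation}\label{Psi}
\Psi\hat\eta=\chi\hat\eta-\rho\hat\eta,\qquad\rho:\mathcal H_B\to\cA(X_B).
\end{equation}
The differential on $\mathcal H_B$ will be $b+\tau$, where $\tau$ maps $\mathcal H_B$ to $\bigoplus_{B'\prec B}\mathcal H_{B'}$. We treat the components in increasing order of $f$.

Suppose that this has been done for all components in a lower set $\Sigma$. If $B$ is maximal in $\Sigma$, then $\Psi$ induces the inclusion $\mathcal H_B\to\mathcal G_B$ on the quotient in \eqref{ses}. By Proposition \ref{local}, the five lemma, and induction on the size of $\Sigma$,
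\begin{equation}\label{qi}
\Psi:\bigoplus_{B\in\Sigma}\mathcal H_B\to\cA(M_\Sigma)\quad\text{is a quasi-isomorphism.}
\end{equation}

Now let $B$ be the next component. The currents already constructed for $B'\prec B$ are supported in $X_B$. By \eqref{qi} and Lemma \ref{deform}, the map $\Psi:\bigoplus_{B'\prec B}\mathcal H_{B'}\to\cA(X_B)$ is a quasi-isomorphism. Over a field, it is thus a homotopy equivalence. The map $\zeta=b\chi-\chi b$ sends $\mathcal H_B$ to $\cA(X_B)$ and anticommutes with $b$. So there is a map $\tau$ anticommuting with the differentials, and there is a homotopy $\rho$, such that
\[
\zeta=\Psi\tau+b\rho-\rho b .
\]
Then $b+\tau$ extends the differential to $\mathcal H_B$, and \eqref{Psi} gives $b\Psi\hat\eta=\Psi(b+\tau)\hat\eta$. This completes the induction.

We let $\partial$ and $\Phi$ be the transposes of this differential and of $\Psi$. Properties (i) and (iii) hold by construction. Property (ii) follows from \eqref{qi} and Lemma \ref{duality}.
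\end{proof}

\section{Spectral gap of the deformed Kodaira Laplacian}\label{s5}
In this section, we find the dimension of $F_T=F_T^*(\alpha)$ and the leading term of its elements. We fix $0<\alpha<\alpha_0$. All constants are independent of $T$.

Let $\Box=(\db+\db^*)^2$. Since $\db_T=\db+T\db f\wedge$ and $\db_T^*=\db^*+T\iota$, Lemma \ref{transport} gives
\begin{equation}\label{bochner}
D_T^2=\Box+\frac{T^2}2|df|^2+\frac T2(L+L^*)\quad\text{on }\Omega^*(M)^G .
\end{equation}
As $Y$ is real, $L+L^*$ has order zero. This is where invariance enters the analysis.

\begin{lemma}\label{apriori}
Let $\hbar=T^{-1/2}$ and $\varpi=(1+T|df|^2)^{1/2}$. For all $j,k\geqslant0$ and $u\in F_T$, we have $\|\varpi^j(\hbar\nabla)^ku\|\leqslant C_{jk}\|u\|$.
\end{lemma}
\begin{proof}
Put $P=\hbar^2D_T^2$. By \eqref{bochner}, $P$ is $\hbar^2\Box+\varpi^2/2$ plus a fixed bundle endomorphism. The derivatives $(\hbar\nabla)^k\varpi$ are bounded for $k\geqslant1$. Pairing $Pu$ with $\varpi^{2j}u$ and using G\aa rding's inequality, we get
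\[
\|\hbar\nabla(\varpi^ju)\|^2+\|\varpi^{j+1}u\|^2\leqslant C_j\left(\|\varpi^jPu\|+\|\varpi^ju\|\right)\|\varpi^ju\| .
\]
The operator $P$ preserves $F_T$ and has norm at most $\alpha/T$ there. Induction on $j$ proves the cases $k\leqslant1$. The other cases follow by induction on $k$, by applying the semiclassical elliptic estimate for $\hbar^2\Box$ to $\varpi^ju$.
\end{proof}

We now describe the model near $B$. The Chern connection splits $TN$ into horizontal and vertical parts and gives a metric on $N$. Accordingly, $\db^N=\db^V+\db^H$, where $\db^V$ is the fiberwise Dolbeault operator and $\db^H$ is the covariant $(0,1)$-derivative along $B$. Put
\[
\mathfrak d=e^{-f_2}\db^Ve^{f_2},\qquad D^V=\mathfrak d+\mathfrak d^*,\qquad D^H=\db^H+\db^{H*}.
\]
Parallel transport is unitary and preserves $f_2$. Hence $D^H$ and $D^V$ anticommute.

On a fiber, $(D^V)^2$ is a sum of one variable operators with spectra $2a_j^\pm\mathbb Z_{\geqslant0}$. Its invariant kernel is the image of the map $K$ defined on $\cV_B$ by
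\begin{equation}\label{K}
K(z^\beta w^{-\gamma-1}\otimes e)=\prod_j\frac{(a_j^-)^{\gamma_j+1}}{\gamma_j!}\;z^\beta\bar w^\gamma\,e^{-\frac12\sum a_j^+|z_j|^2-\frac12\sum a_j^-|w_j|^2}\,d\bar w_1\wedge\cdots\wedge d\bar w_\nu\otimes e .
\end{equation}
Gaussian integration, with $|d\bar w_j|^2=2$, shows that $K$ is an isometry for \eqref{metric}, and that
\begin{equation}\label{resK}
\res(e^{f_2}K\omega)=\omega .
\end{equation}
The map $K$ is parallel. With $D^B=\db^B+\db^{B*}$, we thus have $D^HK=KD^B$ and $K^*D^H=D^BK^*$.

Let $\mathsf g$ be the positive equivariant bundle endomorphism over $V$ that converts the $L^2$-norm of $M$ into that of $N$. It equals $1$ along $B$. With $m=\nu^++\nu$, we define the isometry
\[
(\Lambda_Tu)(x,y)=T^{-m/2}(\mathsf gu)(x,y/\sqrt T),
\]
where only the coefficients of forms, taken in the above splitting, are rescaled. We also put
\[
f_T(x,y)=T\big(f(x,y/\sqrt T)-f(B)\big),\qquad\mathsf g_T(x,y)=\mathsf g(x,y/\sqrt T).
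\]

\begin{lemma}\label{expand}
On $\sqrt TV$, we have
\begin{equation}\label{DT}
\Lambda_TD_T\Lambda_T^{-1}=\sqrt TD^V+D^H+R+T^{-1/2}Q_T .
\end{equation}
Here $R$ is an equivariant vertical differential operator with polynomial coefficients, and $K^*RK=0$. The operator $Q_T$ has order one. Its coefficients and their derivatives are bounded by polynomials in $|y|$, uniformly in $T$.
\end{lemma}
\begin{proof}
By \eqref{theta}, the rescaled $\theta$ is $T^{-1/2}$ times an operator of the type $Q_T$. Up to such a term,
\[
\Lambda_T\db_T\Lambda_T^{-1}=\mathsf g_Te^{-f_T}\big(\sqrt T\db^V+\db^H\big)e^{f_T}\mathsf g_T^{-1}.
\]
Taylor's formula gives $f_T=f_2+T^{-1/2}f_3+O(T^{-1}|y|^4)$ and $\mathsf g_T=1+T^{-1/2}\mathsf g_1+O(T^{-1}|y|^2)$, with the corresponding bounds on derivatives. Since $\db^Hf_2=0$, the right side equals
\[
\sqrt T\,\mathfrak d+\db^H+[\mathfrak d,f_3-\mathsf g_1]
\]
up to a term of the same type. We add the adjoint. The identity $K^*RK=0$ follows from $\mathfrak dK=0$ and $K^*\mathfrak d=0$.
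\end{proof}

For $u\in F_T$, put $\tilde u=\Lambda_T(\chi u)$. Here and below, we take the direct sum over all components $B$. We regard $C^*$ as a space of harmonic forms, and let $j_Tu\in C^*$ be the harmonic part of $K^*\tilde u$. Let $\mathsf O=1-\Delta_y+|y|^2$ be the scalar harmonic oscillator on the fibers.

\begin{proposition}\label{gap}
For large $T$, the map $j_T:F_T\to C^*$ is bijective. For all $u\in F_T$ and $k\geqslant0$,
\begin{equation}\label{approx}
|j_Tu|=(1+O(T^{-1/2}))\|u\|,\qquad\|\mathsf O^k(\tilde u-Kj_Tu)\|\leqslant C_kT^{-1/4}\|u\| .
\end{equation}
\end{proposition}
\begin{proof}
Let $u\in F_T$ be a unit eigenform of $D_T$ with eigenvalue $\lambda$, so $|\lambda|\leqslant\sqrt\alpha$. By Lemma \ref{apriori}, the form $u$ and its derivatives are $O(T^{-\infty})$ away from the fixed set. By the same lemma, $\mathsf O^k\tilde u$, $R\tilde u$ and $T^{-1/2}Q_T\tilde u$ are bounded in $L^2$. Then \eqref{DT} and the anticommutation of $D^V$ and $D^H$ give
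\[
T\|D^V\tilde u\|^2+\|D^H\tilde u\|^2=O(1).
\]
Put $\omega=K^*\tilde u$. The gap in the spectrum of $D^V$ implies $\tilde u=K\omega+O(T^{-1/2})$ in $L^2$.

We next apply $K^*$ to \eqref{DT}. The term $K^*R\tilde u=K^*R(\tilde u-K\omega)$ is $O(T^{-1/2})$ in $L^2(B)$. The term $K^*Q_T\tilde u$ is bounded in the Sobolev space $H^{-1}(B)$. Thus
\[
(D^B-\lambda)\omega=O(T^{-1/2})\quad\text{in }H^{-1}(B).
\]
Since $\alpha<\alpha_0$, the operator $D^B-\lambda$ has a uniformly bounded inverse from $H^{-1}$ to $L^2$ on the complement of the harmonic forms. We conclude that
\begin{equation}\label{L2}
\tilde u=Kj_Tu+O(T^{-1/2})\quad\text{in }L^2 .
\end{equation}
So $j_T$ sends orthonormal eigenforms to vectors that are orthonormal up to $O(T^{-1/2})$. This shows that $\dim F_T\leqslant\dim C^*$ for large $T$. By linearity, \eqref{L2} then holds for all unit vectors of $F_T$, which proves the first estimate in \eqref{approx}. The second follows from \eqref{L2} and $\|\mathsf O^k\psi\|^2\leqslant\|\mathsf O^{2k}\psi\|\,\|\psi\|$.

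Conversely, let $\omega\in C^*$. The form $RK\omega$ is invariant and fiberwise orthogonal to $\ker D^V$. So $(D^V)^{-1}RK\omega$ is defined, and it is a polynomial times the Gaussian in \eqref{K}. By \eqref{DT}, the invariant form
\[
u=\chi\Lambda_T^{-1}\left(K\omega-T^{-1/2}(D^V)^{-1}RK\omega\right)
\]
satisfies $\|u\|=(1+o(1))|\omega|$ and $\|D_Tu\|=O(T^{-1/2})|\omega|$. The min-max principle gives $\dim F_T\geqslant\dim C^*$.
\end{proof}

\section{Analytic realization}\label{s6}
In this section, we compare $\Phi_T$ with $j_T$.

\begin{proof}[Proof of Theorem \ref{main}]
The map $\Phi_T$ is a cochain map because $\Phi$ is. Let $u\in F_T$ be a unit vector, and $\eta$ be a harmonic form with values in $\cV_{B,\kappa}^*$. Put $c=f(B)$. By \eqref{etahat} and \eqref{Psi},
\begin{equation}\label{pair}
\langle\eta,\Phi_Tu\rangle=\int_B(\eta+\eta')\wedge\res(e^{Tf}\chi u)-\langle\rho\hat\eta,e^{Tf}u\rangle .
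\end{equation}
We estimate the two terms separately.

\textbf{Part I}. The current $\rho\hat\eta$ is independent of $T$, has finite order, and has compact support in $\{f<c\}$. By Lemma \ref{apriori} and the Sobolev inequality, each $C^k$-norm of $u$ grows at most polynomially in $T$. So the last term of \eqref{pair} is $O(e^{T(c-\delta)})$ for some $\delta>0$.

\textbf{Part II}. Let $\res_{\kappa'}$ be the component of $\res$ in $\cV_{B,\kappa'}$. When we rescale \eqref{res}, we get the factor $T^{m/2}$ from $\Lambda_T$, the factor $T^{(|\beta|-|\gamma|)/2}$ from $\partial_z^\beta$ and $w^\gamma$, and the factor $T^{-\nu}$ from $d\lambda$. Hence
\[
\res_{\kappa'}(e^{Tf}\chi u)=e^{Tc}\,T^{\kappa'/2}\res_{\kappa'}\left(e^{f_T}\mathsf g_T^{-1}\tilde u\right).
\]
On $\{z=0\}$, we have $f_T\leqslant0$ and $f_2\leqslant0$. So each $z$-derivative of $e^{f_T}\mathsf g_T^{-1}-e^{f_2}$ is bounded there by $T^{-1/2}$ times a polynomial in $|w|$. The norms $\|\mathsf O^k\cdot\|$ control all weighted $C^l$-norms on the fibers, in the $L^2$ sense along $B$. Therefore, \eqref{approx} and \eqref{resK} give
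\[
\res\left(e^{f_T}\mathsf g_T^{-1}\tilde u\right)=j_Tu+O(T^{-1/4})\quad\text{in }L^2(B).
\]
Since $\eta'$ only involves $\kappa'\leqslant\kappa-1$, its contribution to \eqref{pair} is $O(e^{Tc}T^{(\kappa-1)/2})$.

Combining the two parts, we find
\[
e^{-Tf(B)}T^{-\kappa/2}(\Phi_Tu)_{B,\kappa}=(j_Tu)_{B,\kappa}+O(T^{-1/4}).
\]
The theorem now follows from \eqref{normT} and Proposition \ref{gap}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{tunnel}]
We apply \eqref{normal} to $C^*$, with levels $(f(B),\kappa)$. An operator of level $(\ell,r)$ has norm $O(T^{-r/2}e^{-T\ell})$ with respect to $\|\cdot\|_T$. Hence $\Theta=1+O(T^{-1/2})$ in this norm. By Theorem \ref{main}, the map $\Theta^{-1}\Phi_T$ is an isometry up to a factor $1+O(T^{-1/4})$, and it conjugates $\db_T$ to $\bigoplus d_{\ell,r}$. By the min-max principle, corresponding singular values agree up to such a factor. A singular value $\sigma$ of $d_{\ell,r}$ for the fixed metric becomes exactly $\sigma T^{-r/2}e^{-T\ell}$ for $\|\cdot\|_T$.
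\end{proof}

\section{Analytic realization for arbitrary compact groups}\label{s7}
In this section, we prove Theorem \ref{general}. Since no local model is available, we obtain the finite complex from a compact operator, as in the Cartan-Serre finiteness theorem. The comparison of spectra through a bounded homotopy equivalence follows Gromov-Shubin \cite{GS}.

Fix $0<\delta<\ell_0/2$, and call $a\in\mathbb R$ \emph{admissible} if $|a-c_i|\geqslant\delta$ for all $i$. Let $\mathcal F_a$ be the space of invariant $L^2$-forms supported in $\{f\geqslant a\}$. The corresponding subspace of $\widehat C^*$ is the sum of the summands with $c_i>a$. We call an operator between these spaces \emph{filtered} if it is bounded, preserves smooth forms, and respects these subspaces for all admissible $a$.

\begin{proposition}\label{contract}
The space $\widehat C^*$ is finite dimensional and has a differential $\partial$ strictly raising $i$. There are filtered cochain maps $\widehat\Phi:\Omega^*(M)^G\to\widehat C^*$ and $I:\widehat C^*\to\Omega^*(M)^G$, and a filtered operator $\mathsf h$, such that
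\begin{equation}\label{retract}
\widehat\Phi I=1,\qquad1-I\widehat\Phi=[\db,\mathsf h].
\end{equation}
The map $\widehat\Phi$ induces the quasi-isomorphisms stated in Theorem \ref{general}.
\end{proposition}
\begin{proof}
There is $\delta'>0$ such that $\varphi_1\{f\geqslant a\}\subseteq\{f\geqslant a+2\delta'\}$ for all admissible $a$. We multiply the Schwartz kernel of $\db^*\Box^{-1}$ by an invariant cutoff, equal to $1$ near the diagonal and supported in $\{|f(x)-f(x')|<\delta'\}$. This gives an operator $P$ for which $S=1-[\db,P]$ is smoothing. Put $A=SU_1$ and $h=h_1+PU_1$. Then $A$ is a compact cochain map, $h$ is filtered, and
\[
1-A=[\db,h],\qquad A\mathcal F_a\subseteq\mathcal F_{a+\delta'}\quad\text{for admissible }a .
\]

Let $\Pi$ be the Riesz projection of $A$ at $1$. Let $R_A$ be the inverse of $1-A$ on $\ker\Pi$, extended by zero on $\im\Pi$. Both are contour integrals of the resolvent. Since the resolvent set of $A$ is connected, they preserve every closed $A$-invariant subspace. They also preserve smooth forms and commute with $\db$. Thus they are filtered, and $1-\Pi=[\db,hR_A]$.

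The complex $\im\Pi$ is finite dimensional. Suppose that $[a,a']$ consists of admissible numbers. A power of $A$ sends $\mathcal F_a$ into $\mathcal F_{a'}$, and $A$ is invertible on $\im\Pi\cap\mathcal F_a$. So $\im\Pi\cap\mathcal F_a=\im\Pi\cap\mathcal F_{a'}$. The filtration of $\im\Pi$ therefore jumps only across the critical values. We split it, give the $i$-th piece the level $c_i$, and apply Lemma \ref{reduce} with $s_0=0$. This removes a summand with a filtered contraction. We obtain \eqref{retract} for a complex $\mathsf H=\bigoplus_i\mathsf H_i$ whose differential strictly raises $i$.

It remains to identify $\mathsf H$. Take an admissible $a$ with $c_i<a<c_{i+1}$, where $c_{s+1}=+\infty$. By \eqref{retract}, the quotient complex $\bigoplus_{j\leqslant i}\mathsf H_j$ is homotopy equivalent to $\Omega^*(M)^G$ modulo the smooth forms in $\mathcal F_a$. The restriction from the latter complex to $\Omega^*(\{f<a\})^G$ is a homotopy equivalence. Indeed, $U_1$ extends forms from $\{f<a\}$ to $\{f<a+2\delta'\}$, and by \eqref{homotopy} it gives a homotopy inverse. Finally, $M_i=\bigcup_t\varphi_t\{f<a\}$. By Lemmas \ref{duality} and \ref{deform}, the restriction from $M_i$ to $\{f<a\}$ is a quasi-isomorphism.

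We thus have quasi-isomorphisms $\Omega^*(M_i)^G\to\bigoplus_{j\leqslant i}\mathsf H_j$, compatible with the restrictions. Taking mapping cones gives $\mathsf H_i\cong H^*(M_i,M_{i-1};E)^G$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{general}]
Multiplication by $e^{Tf}$ identifies $\db_T$ with $\db$ acting on forms with the norm $\|e^{-Tf}u\|$. We use this picture. On $\widehat C^*$, we multiply a fixed norm on the $i$-th summand by $e^{-Tc_i}$. Then $\|\partial\|\leqslant Ce^{-\ell_0T}$.

Every filtered operator has norm at most $Ce^{2\delta T}$. To see this, cut a form into finitely many pieces supported in sets $\{a\leqslant f\leqslant a+2\delta\}$ with $a$ admissible. The image of such a piece lies at levels at least $a$. The same argument applies to the summands of $\widehat C^*$, with $a=c_i-\delta$.

Choose $\delta$ with $4\delta<\min(\varepsilon,\ell_0-\varepsilon/2)$, and put $F_T=F_T^*(e^{-\varepsilon T})$. For $u\in F_T$, formula \eqref{retract} gives
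\[
\left|\|u\|^2-\langle I\widehat\Phi u,u\rangle\right|\leqslant\|\mathsf h\|\,\|u\|\left(\|\db^*u\|+\|\db u\|\right)\leqslant Ce^{(2\delta-\varepsilon/2)T}\|u\|^2 .
\]
So $\|u\|\leqslant Ce^{2\delta T}\|\widehat\Phi u\|$ for large $T$, and $\widehat\Phi$ is injective on $F_T$.

Let $\Pi_T$ be the orthogonal projection onto $F_T$. Hodge theory gives $1-\Pi_T=[\db,P_T]$ with $\|P_T\|\leqslant e^{\varepsilon T/2}$. Hence
\[
\|1-\widehat\Phi\,\Pi_TI\|=\|[\partial,\widehat\Phi P_TI]\|\leqslant Ce^{(4\delta+\varepsilon/2-\ell_0)T}\to0,
\]
and $\widehat\Phi:F_T\to\widehat C^*$ is surjective. It is therefore a cochain isomorphism, and both it and its inverse have norm at most $Ce^{2\delta T}$.

By \eqref{normal}, the complex $\widehat C^*$ is filtered isomorphic to a sum of one dimensional complexes and of pairs $x\mapsto\partial x$ joining two levels $c_i<c_k$. By Proposition \ref{contract}, these pairs are the finite bars. Each pair contributes a singular value comparable to $e^{-T(c_k-c_i)}$. The singular values of $\db$ on $F_T$ agree with these up to a factor $Ce^{4\delta T}$. The bars do not depend on $\delta$, so letting $\delta\to0$ gives the stated rates.

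Finally, for any two values of $\varepsilon$, the spaces $F_T^*(e^{-\varepsilon T})$ are nested and have the same dimension when $T$ is large. They coincide, so a single $\widehat\Phi$ serves for all $\varepsilon$.
\end{proof}

\section{Examples and corollaries}\label{s8}
In this section, we first identify the complex in the classical cases and compute the metric on its determinant. Then we give three examples of tunneling.

\begin{corollary}\label{cousin}
Suppose that the fixed points are isolated and that $B'\prec B$ implies $\nu_{B'}<\nu_B$. For every $\alpha>0$ and large $T$, the complex $F_T^*(\alpha)$ is isomorphic to the invariant part of the Grothendieck-Cousin complex of the cells $W_B$. For a full flag manifold with a line bundle of dominant weight, the instanton complex of each weight is isomorphic to the corresponding weight space of the dual BGG resolution.
\end{corollary}
\begin{proof}
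Here $\alpha_0=+\infty$. The sets $\{B:\nu_B\leqslant q\}$ are lower sets. Let $X_q$ be the corresponding open sets. By Theorem \ref{top}(ii), the relative cohomology $H^*(X_q,X_{q-1};E)^G$ is $C^q$, placed in degree $q$, and the connecting homomorphisms are $\pm\partial$. This is the definition of the Grothendieck-Cousin complex. We now apply Theorem \ref{main}.

On a flag manifold, the $W_B$ are the Bruhat cells. They form a stratification, so their codimension $\nu_B$ increases along $\prec$. Each cell is a coordinate subspace in an invariant affine chart. Hence its algebraic and analytic local cohomology groups have the same weight spaces, spanned by the monomials $z^\beta w^{-\gamma-1}$. By Kempf's theorem \cite{Ke}, the algebraic Grothendieck-Cousin complex of a dominant line bundle is the dual BGG resolution.
\end{proof}

The complexes $F_T^*(\alpha)$ and $C^*$, with the $L^2$-metric and the fixed metric respectively, induce metrics on the line $\bigotimes_q(\det H^q(M,E)^G)^{(-1)^q}$. The following is the holomorphic analogue of the comparison with the Milnor metric in \cite{BZ}.

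\begin{corollary}
Let $\chi(B,\cV_{B,\kappa})$ be the holomorphic Euler characteristic. As $T\to+\infty$,
\[
\log\frac{\|\cdot\|^2_{F_T}}{\|\cdot\|^2_{C}}=-\sum_{B,\kappa}(-1)^{\nu_B}\chi(B,\cV_{B,\kappa})\big(2Tf(B)+\kappa\log T\big)+O(T^{-1/4}).
\]
\end{corollary}
\begin{proof}
Take determinants in Theorem \ref{main} and use \eqref{normT}.
\end{proof}

\begin{example}\label{sphere}
Let $M=\mathbb{CP}^1$ with the metric $|dz|^2/(1+|z|^2)^2$, and $f=\frac12|z|^2/(1+|z|^2)$. Let $E=\mathcal O(l)$ with the Fubini-Study metric. We lift the circle action so that the local section $z^k$ is invariant, where $k\geqslant0$ and $k>l$. At infinity, this section is $w^{l-k}$ with $w=1/z$. So $C^0=\mathbb Cz^k$, $C^1=\mathbb Cw^{l-k}$, and $\partial z^k=\pm w^{l-k}$. By \eqref{metric} and Corollary \ref{tunnel}, the only small eigenvalue on invariant sections is
\[
\frac{2\,T^{2k-l+1}}{k!\,(k-l-1)!}\,e^{-T}\left(1+O(T^{-1/4})\right).
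\]
Thus tunneling detects the pole that prevents $z^k$ from extending.
\end{example}

\begin{example}\label{poly}
Let $M=Z\times\mathbb{CP}^1$, where $Z$ is an elliptic curve with a flat unitary coordinate $x$. The action and $f$ are those of Example \ref{sphere}. Let $E$ be the Hermitian bundle $\mathcal O\oplus\mathcal O(1)$ with the holomorphic structure
\[
\db(u_0,u_1)=(\db u_0,\ \db u_1+z\,d\bar x\wedge u_0).
\]
We lift the action so that the sections $1$ of $\mathcal O$ and $z$ of $\mathcal O(1)$ are invariant. Then $\cV_B=0$ at infinity. At $B=Z\times\{0\}$, the bundle $\cV_B$ is spanned by $1$ and $z$, with $\kappa=1$ and $\kappa=2$. The only nonzero differential is $\partial1=z\,d\bar x$. Corollary \ref{tunnel} gives an eigenvalue
\[
\frac2T\left(1+O(T^{-1/4})\right).
\]
It occurs because $E$ does not split on the first infinitesimal neighborhood of $B$. It belongs to the complex of Theorem \ref{main}, but not to that of Theorem \ref{general}.
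\end{example}

\begin{example}
Let $G=SU(2)$ act diagonally on $M=\mathbb{CP}^1\times\mathbb{CP}^1$, with equal round metrics on the factors. Let $f=|\mu|^2/2$ and $E=\mathcal O(-k,-k)$, where $k\geqslant1$. Here $0$ is a singular value of $\mu$. The critical set consists of the antidiagonal, where $f=0$, and the diagonal, where $f=c_2$. The set $M_1$ is the complement of the diagonal. It is Stein and homogeneous under $SL_2(\mathbb C)$. Its invariant cohomology is spanned by $s^{-k}$, where $s$ is the invariant section of $\mathcal O(1,1)$ vanishing on the diagonal. This class does not extend to $M$, so there is exactly one finite bar. By Theorem \ref{general}, the Tian-Zhang Laplacian has exactly one exponentially small eigenvalue on invariant sections, and it equals $e^{-2Tc_2+o(T)}$.
\end{example}

\end{document}
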